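\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{atheorem}[subsection]{Theorem}
\newtheorem{adefinition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{aremark}[subsection]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fX}{\mathfrak X}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\ur}{\mathrm{ur}}
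\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Generic cohomology via small polydiscs]{A short proof of generic vanishing for compact unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Caraiani and Scholze that the generic part of the mod $\ell$ cohomology of a compact unitary Shimura variety lies in the middle degree, including the existence of the associated Galois representations. The main point is that a Whittaker-type character of a deep congruence subgroup at an auxiliary prime $p$ defines a local system which has no cohomology on small $p$-adic polydiscs away from the ordinary locus. The argument uses no perfectoid Shimura varieties, Igusa varieties, perverse sheaves, or geometrization of the local Langlands correspondence.
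\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G/\Q$ be a unitary similitude group in $n$ variables, attached to a CM field $F$ which contains an imaginary quadratic field. Suppose that its Shimura varieties $S_K$ are compact, and let $d$ be their dimension. With complex coefficients, the cohomology of $S_K$ is computed by automorphic representations, and those which are tempered at infinity are seen only in degree $d$.

Caraiani and Scholze, \cite{CS17}, found an analogue for torsion coefficients, in which temperedness is replaced by a condition at an auxiliary prime. The purpose of this paper is to prove their theorem by more elementary means. In the following statement, $S_K$ is one of the Shimura varieties treated in \cite{CS17}; they are listed in Section~\ref{conclusion}.

\begin{atheorem}\label{main intro}
Let $\m$ be a system of Hecke eigenvalues with $H^i(S_K,\F_\ell)_\m\neq 0$.
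\begin{enumerate}
\item There is a Galois representation $\rho_\m:\Gal(\bar F/F)\to GL_n(\bar\F_\ell)$ attached to $\m$.
\item If $\rho_\m$ is unramified and generic at all places above some prime $p\neq\ell$ which splits completely in $F$, then $i=d$.
\end{enumerate}
\end{atheorem}

\begin{aremark}
We also prove the finer statement \cite[Theorem 6.3.1]{CS17}, in which $p$ need not split completely and only some of the places above $p$ matter; see Theorem~\ref{main theorem}. There is no restriction on $\ell$, and the restriction on signatures made in that statement is not needed.
\end{aremark}

\begin{aremark}
The proof in \cite{CS17} identifies the fibres of the Hodge-Tate period map with Igusa varieties, proves a perversity theorem on the flag variety, and applies Shin's trace formula for Igusa varieties. For Harris-Taylor Shimura varieties there is an earlier result of Boyer, \cite{Boyer}. The shortest proof of the vanishing statement known to us is that of Koshikawa, \cite{Kos}. It removes Shin's formula, but keeps the geometry of the period map and adds the work of Fargues and Scholze, \cite{FS}. This approach is developed further in \cite{HL}, \cite{DvHKZ} and \cite{AHTW}. Yang and Zhu, \cite{YZ}, use instead Igusa stacks and the unipotent categorical local Langlands correspondence. These papers treat many Shimura varieties that we do not consider. We use no result from any of them.
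\end{aremark}

\begin{aremark}
The geometric ingredients of our proof of Theorem~\ref{main intro} are Serre-Tate theory, the Hodge-Tate sequence of a single $p$-divisible group, the Hasse invariant, and Artin vanishing for smooth affinoids. Automorphic forms enter only in part (1), through the existence of Galois representations in characteristic $0$. In particular, part (1) is not deduced from \cite{Scholze}.
\end{aremark}

The notion of genericity is the following one.

\begin{adefinition}\label{def generic}
Let $v\nmid\ell$ be a finite place with residue field of order $q_v$. A tuple $(x_1,\ldots,x_n)$ in $\bar\F_\ell^\times$ is \emph{generic at $v$} if $x_i\neq q_vx_j$ whenever $i\neq j$. A Galois representation which is unramified at $v$ is \emph{generic at $v$} if its Frobenius eigenvalues are.
\end{adefinition}

The condition ``decomposed generic'' of \cite{CS17} asks in addition that the $x_i$ be distinct. As in \cite{Kos}, this will not be needed.

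\textbf{The basic idea.} As in \cite{CS17}, we want to show that the generic cohomology comes from the ordinary locus at $p$, which is affine. We detect genericity by a single character. Let $\Gamma_m$ be the principal congruence subgroup of level $p^m$ in $GL_n(\Z_p)$, fix an embedding $\psi:\Q_p/\Z_p\hookrightarrow\bar\F_\ell^\times$, and put
\[
\psi_m:\Gamma_m/\Gamma_{2m}\to\bar\F_\ell^\times\ ,\qquad \psi_m(\gamma)=\psi\big(p^{-2m}(\gamma_{2,1}+\gamma_{3,2}+\cdots+\gamma_{n,n-1})\big)\ .
\]
Every unramified principal series representation contains $\psi_m$, and the generic ones are irreducible. It is therefore enough to control the $\psi_m$-eigenspace of the cohomology at level $p^{2m}$. This eigenspace is the cohomology of a local system $\cV_m$ on $S_K$.

Now view $S_K$ as a $p$-adic analytic space. On a polydisc of the right radius, $\cV_m$ is a sum of Kummer local systems attached to equations $y^{p^m}=1+\lambda$, where $\lambda$ is a linear form. Such a local system has no cohomology unless it is trivial. We will see that $\lambda$ measures the failure of a rational regular nilpotent matrix $J$ to preserve the Hodge-Tate filtration. The only subspaces preserved by $J$ are the kernels of its powers, which are rational, and a rational Hodge-Tate filtration occurs only at ordinary points. So, for large $m$, everything outside an affinoid neighbourhood of the ordinary locus is covered by polydiscs on which $\cV_m$ has no cohomology, and Artin vanishing applies to what is left.

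\textbf{The steps of the proof.} Section~\ref{sec monodromy} computes $\lambda$. Section~\ref{sec vanishing} deduces the following result, where $K(2m)\subset K$ is a subgroup of level $p^{2m}$, and $\psi_m$ is now a product over places above $p$.

\begin{atheorem}\label{whittaker intro}
For all large $m$, the $\psi_m$-eigenspace of $H^i(S_{K(2m)},\bar\F_\ell)$ is zero for $i\neq d$.
\end{atheorem}

Section~\ref{sec reps} proves two facts about representations which do not contain $\psi_m$. The first is that generic Satake parameters do not occur in their cohomology at hyperspecial level; this gives part (2) of Theorem~\ref{main intro}. The second is a relation between diamond operators. In Section~\ref{sec final}, we show that this relation cannot hold at $2d+1$ suitable auxiliary primes at once. Together with Theorem~\ref{whittaker intro}, this gives the next result, and hence part (1).

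\begin{atheorem}\label{lifting intro}
After raising the level at finitely many auxiliary primes, every system of Hecke eigenvalues in $H^\ast(S_K,\bar\F_\ell)$ lifts to the $\bar\Q_\ell$-cohomology of degree $d$.
\end{atheorem}

\begin{aremark}
Several of the ideas are borrowed. The characters $\psi_m$ are those used by Rodier, \cite{Rodier}, and by M{\oe}glin and Waldspurger, \cite{MW87}, to study Whittaker models. The formula for $\lambda$ is a finite level version of the relation between the geometric Sen operator and the Kodaira-Spencer map, cf.~\cite{Pan}, \cite{RC}, \cite{Howe}. At ordinary points it goes back to \cite{Katz}, where one also finds Drinfeld's device of lifting a point and multiplying by $p^m$. Kummer sheaves on discs play the role of Artin-Schreier sheaves, as in Ramero's Fourier transform, \cite{Ramero}. The auxiliary primes in Theorem~\ref{lifting intro} are modelled on \cite{Taylor} and \cite{CG}, and Lemma~\ref{amplitude} is an easy case of an inequality of Carlsson, \cite{Carlsson}, cf.~\cite{ABIM}.
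\end{aremark}

\textbf{Notation and conventions.} We write $k=\bar\F_\ell$. Representations of $p$-adic groups are smooth, with coefficients in $k$, and neither induction nor Jacquet modules are normalized. A superscript $\psi_m$ denotes an eigenspace; passing to it is exact, as $p\neq\ell$.

Analytic spaces are taken in the sense of Berkovich. The letter $C$ stands for any complete algebraically closed extension of $\mathbb C_p$, and we fix an isomorphism $\Z_p(1)\cong\Z_p$ over $\mathbb C_p$. The choice between arithmetic and geometric Frobenius plays no role, since Definition~\ref{def generic} is invariant under $x_i\mapsto x_i^{-1}$.

\section{Monodromy on small polydiscs}\label{sec monodromy}

In this section, we compute to first order how the $p$-power torsion of the universal abelian variety varies over a small polydisc.

\subsection{Setup}\label{setup}
Let $F=F^+\cK$, with $F^+$ totally real and $\cK$ imaginary quadratic. Fix a PEL datum of type A, given by a central simple $F$-algebra $B$ with involution and a $B$-module $V$, and let $n^2=\dim_F\End_B(V)$. We assume that the similitude group $G$ is anisotropic modulo its centre.

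Let $p\neq\ell$ be a prime which is unramified in $F$ and splits as $uu^c$ in $\cK$. Let $K=K_pK^p$, with $K_p$ hyperspecial and $K^p$ neat. Then we may identify
\[
G(\Q_p)=\Q_p^\times\times\prod_{v|u}GL_n(F_v)\ ,\qquad K_p=\Z_p^\times\times\prod_{v|u}GL_n(\cO_{F_v})\ .
\]
Fix an isomorphism $\iota:\bar\Q_p\cong\mathbb C$. An embedding $\tau:F\to\bar\Q_p$ then has a signature $(p_\tau,q_\tau)$, and we write $\tau|v$ if it induces the place $v$. Call $v|u$ \emph{active} if $p_\tau q_\tau\neq0$ for some $\tau|v$. Fix a set $\Sigma$ of places above $u$ which contains all the active ones, so that $d=\sum_{v\in\Sigma}\sum_{\tau|v}p_\tau q_\tau$. Put
\[
\cO=\prod_{v\in\Sigma}\cO_{F_v}\ ,\quad G_\Sigma=GL_n(\cO[1/p])\ ,\quad \Gamma_\nu=\ker\big(GL_n(\cO)\to GL_n(\cO/p^\nu)\big)\ .
\]
Let $K(\nu)\subset K$ be obtained by replacing the factor $\Gamma_0$ with $\Gamma_\nu$.

Let $J$ be the matrix with $Je_1=0$ and $Je_{j+1}=e_j$. With $\psi$ as in the introduction, define a character of $\Gamma_m/\Gamma_{2m}$, for $m\geq1$, by
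\[
\psi_m(1+p^mA)=\psi\big(p^{-m}\tr(JA)\big)\ ,
\]
where the trace is taken on the $\Z_p$-module $\cO^n$. It is trivial on upper triangular matrices.

By \cite{Kottwitz} and \cite{Lan}, $S_K$ has a smooth projective model $\fX$ over $\cO_{\mathbb C_p}$, which is a union of components of a moduli space of abelian varieties $\mathcal A$ with extra structure. Let $X$ and $X_\nu$ be the analytic spaces over $\mathbb C_p$ attached to $S_K$ and $S_{K(\nu)}$, so that $X(C)=\fX(\cO_C)$. For $v|u$, let $\cG_v$ be the $p$-divisible group with $\cO_{F_v}$-action which is Morita equivalent to $\mathcal A[v^\infty]$, and put $\cG=\prod_{v\in\Sigma}\cG_v$. We use the moduli problem only through the following standard properties.
\begin{enumerate}
\item[(M1)] The Tate module of $\cG_v$ has rank $n$ over $\cO_{F_v}$. The $\tau$-parts of $\Lie\cG_v$ and of $\omega_{\cG_v^\vee}$ have ranks $p_\tau$ and $q_\tau$.
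\item[(M2)] The cover $X_\nu\to X$ parametrizes $\cO/p^\nu$-bases of $\cG[p^\nu]$.
\item[(M3)] A tangent vector at a geometric point of the special fibre of $\fX$ is zero if it induces the trivial deformation of $\cG$ with its $\cO$-action.
\end{enumerate}
Property (M3) is the Serre-Tate theorem: the group $\mathcal A[(u^c)^\infty]$ is dual to $\mathcal A[u^\infty]$, and $\cG_v$ is rigid for $v\notin\Sigma$ by Grothendieck-Messing theory.

\subsection{The Hodge-Tate and Kodaira-Spencer maps}\label{HT and KS}
Fix $x\in X(C)$, and write
\[
\Lambda_x=T_p\cG_x\ ,\qquad L_x=\Lie\cG_x\ ,\qquad \omega_x=\omega_{\cG_x^\vee}\ .
\]
A point $a$ of $\cG[p^\nu]$, over any base, is a homomorphism $\cG^\vee[p^\nu]\to\mathbb G_m$. Its differential at the origin is a section $\alpha(a)$ of $\omega_{\cG^\vee}/p^\nu$. Passing to the limit, for $\cG_x$ and for its dual, gives the Hodge-Tate maps
\[
\alpha:\Lambda_x\to\omega_x\ ,\qquad \alpha':\Lambda_x^\vee\to L_x^\vee\ .
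\]
For $A=\sum_i a_i\otimes b_i\in\End_\cO(\Lambda_x)\subset\Lambda_x\otimes_{\Z_p}\Lambda_x^\vee$, put
\[
\theta(A)=\sum_i\alpha(a_i)\otimes\alpha'(b_i)\in\Hom_{\cO\otimes\cO_C}(L_x,\omega_x)\ .
\]
In other words, $\theta(A)$ is the composite $L_x\to\Lambda_x\otimes\cO_C\xrightarrow{A}\Lambda_x\otimes\cO_C\to\omega_x$.

Choose \'etale coordinates $t=(t_1,\ldots,t_d)$ on $\fX_{\cO_C}$ which vanish along $x$. They identify the completion along $x$ with $\Spf\cO_C[[t]]$, and the tangent space with $\cO_C^d$. As $\cG$ is formally smooth, \cite[II.3.3]{Messing}, any $a\in\cG_x[p^\nu](\cO_C)$ has a lift $\tilde a\in\cG(\cO_C[[t]])$. Then $p^\nu\tilde a$ is a point of the formal group $\widehat\cG$ which vanishes at $t=0$. Its derivative there is a linear map $\cO_C^d\to L_x$.

\begin{lemma}\label{KS}
For each $\nu\geq1$, there is an isomorphism
\[
\kappa:(\cO_C/p^\nu)^d\to\Hom_{\cO\otimes\cO_C}(\omega_x,L_x)/p^\nu
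\]
such that, for all $a$ and $\tilde a$ as above, the derivative of $p^\nu\tilde a$ in a direction $\xi$ is congruent to $\kappa(\xi)\alpha(a)$ modulo $p^\nu$.
\end{lemma}

\begin{proof}
Let $R$ be any $\cO_C/p^\nu$-algebra. Lift $a\in\cG_x[p^\nu](R)$ to $R[t]/(t)^2$ and multiply by $p^\nu$. The result lies in $L_x^d\otimes R$, and is independent of the lift because $p^\nu R=0$. This defines an $\cO$-linear homomorphism from $\cG_x[p^\nu]$ to a vector group over $\cO_C/p^\nu$. By Cartier duality, $\alpha$ is the universal homomorphism to a vector group, \cite[IV.1]{Messing}. This gives a linear map $\kappa$ with the stated property.

The source and target of $\kappa$ are free of rank $d$, so it suffices to prove injectivity over the residue field. Let $\cG_0$ be the special fibre of $\cG_x$, let $\xi$ be a tangent vector with $\kappa(\xi)=0$, and let $\cG_\xi$ be the corresponding deformation over the dual numbers. Lifting and multiplying by $p^\nu$ defines homomorphisms $\cG_0(R)\to\cG_\xi(R[\epsilon])$, functorial in the algebra $R$ over the residue field. Since $\kappa(\xi)=0$, this map of sheaves kills $\cG_0[p^\nu]$, so it has the form $\sigma\circ p^\nu$. By the adjunction for Weil restriction, $\sigma$ is an $\cO$-linear homomorphism from the trivial deformation of $\cG_0$ to $\cG_\xi$. It lifts the identity, so it is an isomorphism, and $\xi=0$ by (M3).
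\end{proof}

\subsection{A Kummer class}
For $r\geq1$, let $\D_r(x)\subset X_C$ be the locus of points congruent to $x$ modulo $p^r$. This is the closed polydisc $|t_i|\leq|p|^r$.

\begin{prop}\label{monodromy}
Let $m\geq1$, and use the coordinates $s=t/p^{m+2}$ on $\D_{m+2}(x)$.
\begin{enumerate}
\item The group $\cG[p^m]$ is constant on $\D_{m+2}(x)$. Thus each $\gamma\in\pi_1(\D_{m+2}(x),x)$ acts on $\Lambda_x$ as $1+p^mA_\gamma$, for some $A_\gamma\in\End_\cO(\Lambda_x)$.
\item For $A\in\End_\cO(\Lambda_x)$, the character $\gamma\mapsto\tr(AA_\gamma)\in\Z/p^m\cong\mu_{p^m}$ is the Kummer character of a unit $f\in\cO_C\langle s\rangle^\times$ with $f(0)=1$, whose linear term $\lambda$ satisfies
\[
\lambda(\xi)\equiv-p^2\tr\big(\kappa(\xi)\theta(A)\big)\pmod{p^m}\qquad\text{for all }\xi\in\cO_C^d\ .
\]
Here $\kappa$ is the map of Lemma~\ref{KS} for $\nu=2m$.
\end{enumerate}
\end{prop}

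\begin{proof}
Let $R=\cO_C\langle s\rangle$. For $r\geq2$, the logarithm is an isomorphism from $\widehat\cG(p^rR)$ onto $p^r\Lie\cG_R$, since its terms of degree $j$ have denominators dividing $j$. A point of $\cG(\cO_C[[t]])$ which vanishes at $t=0$ restricts to an element of $\widehat\cG(p^{m+2}R)$. It can therefore be written as $p^mz$, with $z\in\widehat\cG(p^2R)$ and $z(0)=0$.

For (1), lift $a\in\cG_x[p^m](\cO_C)$ to $\tilde a$ and write $p^m\tilde a=p^mz$. Then $\tilde a-z\in\cG[p^m](R)$ is a section through $a$. The same argument applies to $\cG^\vee$.

For (2), it is enough by additivity to treat the character $\gamma\mapsto b(A_\gamma a)$, for $a\in\Lambda_x$ and $b\in\Lambda_x^\vee$, and to find $f$ with
\[
\lambda(\xi)\equiv-p^2\langle\kappa(\xi)\alpha(a),\alpha'(b)\rangle\pmod{p^m}\ .
\]
View $a$ as a point of $\cG_x[p^{2m}]$. View $b$ as a point of $\cG_x^\vee[p^m]$, and extend it as in (1) to a homomorphism $b:\cG[p^m]_R\to\mu_{p^m}$. Our character is $\gamma\mapsto b(\gamma a-a)$.

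Lift $a$ to $\tilde a$ and write $p^{2m}\tilde a=p^mz$ as above. By Lemma~\ref{KS}, the derivative of $z$ at $s=0$ is congruent to $\xi\mapsto p^2\kappa(\xi)\alpha(a)$ modulo $p^{2m}$. The section of $\cG[p^m]$ through $p^ma$ is $p^m\tilde a-z$. Hence $\gamma\mapsto\gamma a-a$ is the monodromy of the $\cG[p^m]$-torsor $[p^m]^{-1}(p^m\tilde a-z)$. Subtracting $\tilde a$ identifies this torsor with $[p^m]^{-1}(-z)$.

Consider now the universal such torsor $[p^m]^{-1}(\widehat\cG)\to\widehat\cG=\Spf R[[Z]]$, where $Z$ is a system of coordinates. Its pushout along $b$ is a $\mu_{p^m}$-torsor which is trivialized along $Z=0$. By Kummer theory, there are a power series $\varphi\in1+(Z)R[[Z]]$ and a function $g$ on $[p^m]^{-1}(\widehat\cG)$ such that
\[
g^{p^m}=\varphi\circ[p^m]\ ,\qquad g(0)=1\ ,\qquad g(w+w')=g(w)b(w')\ \text{ for }w'\in\cG[p^m]\ .
\]
Differentiating the first equation at the origin gives $p^mdg=p^md\varphi$, so $dg=d\varphi$ there. The other two show that $g$ restricts to $b$ on $\cG[p^m]$. Thus, at $s=0$, the differential of $\varphi$ at the origin is $\alpha'(b)$ modulo $p^m$. The unit $f=\varphi(-z)$ has the required Kummer character, and the chain rule gives its linear term.
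\end{proof}

\section{The cohomology at deep level}\label{sec vanishing}

The aim of this section is to prove Theorem~\ref{whittaker intro}. We keep the notation of Section~\ref{setup}. Any $\cO$-basis of $\Lambda_x$ makes $J$ into an endomorphism of $\Lambda_x$, so that $\theta(J)$ is defined.

\subsection{Away from the ordinary locus}
We recall two results. The first is due to Tate and Fargues; see \cite{Fargues} and \cite[Theorem B]{SW}.

\begin{thm}\label{HT}
For a $p$-divisible group $\cH$ over $\cO_C$, the Hodge-Tate maps give an exact sequence
\[
0\to\Lie\cH\otimes C\to T_p\cH\otimes C\to\omega_{\cH^\vee}\otimes C\to0\ .
\]
The functor sending $\cH$ to the pair $(T_p\cH,\ \Lie\cH\otimes C\subset T_p\cH\otimes C)$ is fully faithful.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{GN}}]\label{hasse}
There is a section $\Ha$ of a very ample power of the Hodge line bundle on $\fX$ whose nonvanishing locus in the special fibre is the $\mu$-ordinary locus.
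\end{thm}

Here a point is $\mu$-ordinary if, for each $v|u$, the slopes of $\cG_v$ are the numbers $\#\{\tau|v:p_\tau\geq j\}/[F_v:\Q_p]$ for $j=1,\ldots,n$, each counted $[F_v:\Q_p]$ times.

Using the metric given by the integral model, define compact analytic domains
\[
U=\{|\Ha|\geq|p|\}\ ,\qquad Y=\{|\Ha|\leq|p|\}
\]
which cover $X$. The domain $U$ is affinoid: if the sections $\sigma_i$ embed $\fX$ in projective space, then the functions $p\sigma_i/\Ha$ embed $U$ as a closed subspace of a unit polydisc.

\begin{prop}\label{nonstationary}
There is an integer $c\geq1$ such that $\theta(J)\not\equiv0\pmod{p^c}$ for every $C$, every $x\in Y(C)$ and every $\cO$-basis of $\Lambda_x$.
\end{prop}

\begin{proof}
We first show that $\theta(J)\neq0$. Otherwise, by Theorem~\ref{HT}, $J$ preserves the subspace $L_x\otimes C$ of $\Lambda_x\otimes C=\bigoplus_\tau C^n$. As $J$ is a single Jordan block on each summand, the $\tau$-part of this subspace is spanned by $e_1,\ldots,e_{p_\tau}$. For $v\notin\Sigma$ the same is true in any basis, since then $p_\tau\in\{0,n\}$. By full faithfulness, each $\cG_{v,x}$ is a product of $n$ groups whose Tate modules have rank one over $\cO_{F_v}$, and the $j$-th factor has dimension $\#\{\tau|v:p_\tau\geq j\}$. The special fibre of each factor is isoclinic, because every isoclinic part has height divisible by $[F_v:\Q_p]$. So $x$ has $\mu$-ordinary reduction, which contradicts $x\in Y$.

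The uniform bound follows by compactness. The class of $\theta(J)$ modulo $p^\nu$ depends only on the basis modulo $p^\nu$. Let $Z_\nu\subset Y\times_XX_\nu$ be the locus where it vanishes. We claim that $Z_\nu$ is closed. Take an affine open of the $p$-adic completion of $\fX$ on which $\Lie\cG$ and $\omega_{\cG^\vee}$ are free, and let $R$ be the affinoid algebra of its preimage in $X_\nu$. The points of $\cG[p^\nu]$ and $\cG^\vee[p^\nu]$ given by the universal basis are defined over $R$, hence by finiteness over the integrally closed subring $R^\circ$. So $\theta(J)$ modulo $p^\nu$ is a matrix over $R^\circ/p^\nu$. If $f_i\in R^\circ$ lift its entries, then $Z_\nu$ is defined here by $|f_i|\leq|p|^\nu$, which proves the claim.

If all the compact spaces $Z_\nu$ were nonempty, so would be their inverse limit. A point of the limit gives a field $C$, a point $x\in Y(C)$ and a basis of $\Lambda_x$ with $\theta(J)=0$. Hence some $Z_c$ is empty.
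\end{proof}

\begin{remark}
If $p$ splits completely, then $\Ha$ is a lift of a power of the classical Hasse invariant, and full faithfulness is not needed. Indeed, if $\theta(J)=0$, then the homomorphisms $e_1,\ldots,e_{p_\tau}:\cG_{v,x}^\vee\to\mu_{p^\infty}$ have zero differential. As $\cO_C$ has characteristic $0$, they kill the identity component. So the \'etale quotient of $\cG_{v,x}^\vee$ has height at least $p_\tau=n-\dim\cG_{v,x}^\vee$, which means that the reduction is ordinary.
\end{remark}

\subsection{Acyclic polydiscs}
We use the following facts about \'etale cohomology over $C$, with torsion coefficients prime to $p$.
\begin{enumerate}
\item[(E1)] For a morphism $q$ of compact Hausdorff analytic spaces, the stalks of $Rq_\ast$ are the cohomology of the geometric fibres, \cite[Theorem 5.3.1]{Ber93}. In particular, there is a Mayer-Vietoris sequence for a cover by two compact analytic domains.
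\item[(E2)] A closed polydisc has the cohomology of a point, and the analytic and algebraic cohomology of a projective variety agree, \cite[\S\S6--7]{Ber93}.
\item[(E3)] With constant coefficients, a smooth affinoid of dimension $d$ has no cohomology in degrees above $d$, \cite{Ber96}; see also \cite{Hansen}.
\end{enumerate}

Let $\cL_m$ be the rank one local system on $X_m$ given by the $\psi_m$-eigenspace in the direct image of $k$ along $X_{2m}\to X_m$. Let $\cV_m$ be the direct image of $\cL_m$ on $X$. Then
\[
H^i(X,\cV_m)=H^i(S_{K(2m)},k)^{\psi_m}\ .
\]

\begin{prop}\label{acyclic}
Let $c$ be as in Proposition~\ref{nonstationary}, and let $m\geq2c+6$. Put $j=\lceil m/2\rceil+1$ and $r=m+2+j$. Then $R\Gamma(\D_r(x),\cV_m)=0$ for every $C$ and every $x\in Y(C)$.
\end{prop}

\begin{proof}
The choice of $j$ ensures that
\[
2j\geq m+2\qquad\text{and}\qquad c+2+j\leq m\ .
\]
By Proposition~\ref{monodromy}~(1), the preimage of $\D_{m+2}(x)$ in $X_m$ is a disjoint union of copies of $\D_{m+2}(x)$. Fix one copy, and lift the corresponding basis of $\Lambda_x/p^m$ to a basis of $\Lambda_x$. On this copy, $\cL_m$ is attached to a faithful character of $\mu_{p^m}$ and to the torsor $y^{p^m}=f$, where $f$ is given by Proposition~\ref{monodromy}~(2) with $A=J$.

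The trace pairing between $\Hom_{\cO\otimes\cO_C}(\omega_x,L_x)$ and $\Hom_{\cO\otimes\cO_C}(L_x,\omega_x)$ is perfect, because $\cO\otimes\cO_C=\prod_\tau\cO_C$. As $\kappa$ is surjective and $\theta(J)$ is not divisible by $p^c$, the linear term $\lambda$ of $f$ is not divisible by $p^{c+2}$.

Now restrict to $\D_r(x)$, by putting $s=p^js'$. After a linear change of the coordinates $s'$, we have
\[
f\equiv1+\varpi s_1'\pmod{p^{2j}}\ ,\qquad\text{where }|p|^m<|\varpi|<1\ .
\]
All elements of $1+p^{m+2}\cO_C\langle s'\rangle$ are $p^m$-th powers. So we may replace $f$ by $1+\varpi s_1'$, and the total space of the torsor becomes the product of a polydisc with
\[
\{y:\ |y^{p^m}-1|\leq|\varpi|\}\ .
\]
Like any preimage of a closed disc under a nonconstant polynomial, this set is a finite disjoint union of closed discs. By (E2), $\cL_m$ has no cohomology in positive degrees on $\D_r(x)$.

If it had a nonzero section, the torsor would be trivial. Then $1+\varpi s_1'$ would be the $p^m$-th power of an element of $\cO_C\langle s'\rangle$, and comparing linear terms would give $|\varpi|\leq|p|^m$, a contradiction.
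\end{proof}

\subsection{Concentration in the middle degree}

\begin{thm}\label{whittaker}
For all sufficiently large $m$ and all $i\neq d$,
\[
H^i(S_{K(2m)},k)^{\psi_m}=0\ .
\]
\end{thm}

\begin{proof}
Take $m$ and $r$ as in Proposition~\ref{acyclic}, and let $Y'$ be either $Y$ or $Y\cap U$. The function $\max(|\Ha|,|p|^r)$ is constant on each $\D_r(x)$, and $r\geq2$. Hence $\D_r(x)\subset Y'_C$ for all $x\in Y'(C)$.

Let $Z\subset Y'\times Y'$ be the compact analytic domain of pairs of points which are congruent modulo $p^r$, with projections $q_1$ and $q_2$. The geometric fibres of $q_1$ are the polydiscs $\D_r(x)$. By (E1) and Proposition~\ref{acyclic}, we have $Rq_{1\ast}q_2^\ast\cV_m=0$, and so $R\Gamma(Z,q_2^\ast\cV_m)=0$. The diagonal is a section of $q_2$, so $R\Gamma(Y',\cV_m)$ is a direct summand of this complex, and vanishes too.

The Mayer-Vietoris sequence now gives $R\Gamma(X,\cV_m)=R\Gamma(U,\cV_m)$. This is a direct summand of the cohomology of the smooth affinoid $U\times_XX_{2m}$, so (E3) gives the theorem for $i>d$. The same holds with $\psi^{-1}$ in place of $\psi$, and Poincar\'e duality gives the theorem for $i<d$.
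\end{proof}

\section{Degenerate representations}\label{sec reps}

This section is purely local. We study the following class of representations of $G_\Sigma$.

\begin{defn}
A representation $\Pi$ of $G_\Sigma$ is \emph{degenerate} if $\Pi^{\psi_m}=0$ for all sufficiently large $m$.
\end{defn}

This property passes to subquotients and to finite direct sums.

\subsection{Recollections on Jacquet modules}
Let $P=TN\subset G_\Sigma$ be the upper triangular Borel subgroup, let $\bar N$ be the opposite unipotent group, and let $W$ be the Weyl group. Let $I\subset\Gamma_0$ be the group of matrices which are upper triangular modulo $p$, and let $I_1$ be its maximal pro-$p$ subgroup. Put $T_0=T\cap I$. We have the Iwahori decomposition $I_1=N_0T_1\bar N_1$, and $I/I_1=T_0/T_1$. Let $z=\diag(p^{n-1},\ldots,p,1)$. The following lemma is well known.

\begin{lemma}\label{jacquet}
For any representation $\Pi$, the map $\Pi^{I_1}\to(\Pi_N)^{T_1}$ is bijective.
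\end{lemma}

\begin{proof}
Write $e_H$ for averaging over a pro-$p$ group $H$. The operator $U_z=e_{I_1}z$ is invertible on $\Pi^{I_1}$. Indeed, all double cosets are invertible in the pro-$p$ Iwahori Hecke algebra once $p$ is invertible, by the braid and quadratic relations, \cite[\S4]{Vig16}. The Iwahori decomposition gives
\[
U_z^jv=e_{N_0}z^jv=z^je_{z^{-j}N_0z^j}v\ .
\]
If $v$ maps to zero in $\Pi_N$, then this vanishes for large $j$, so $v=0$.

Conversely, lift $\bar v\in(\Pi_N)^{T_1}$ to $v\in\Pi^{T_1}$. For large $j$, the vector $z^jv$ is fixed by $\bar N_1$, so $e_{N_0}z^jv\in\Pi^{I_1}$. As $U_z$ induces $z$ on $\Pi_N$, the vector $U_z^{-j}e_{N_0}z^jv$ maps to $\bar v$.
\end{proof}

\subsection{Generic Satake parameters}
Let $\cH_\Sigma=k[\Gamma_0\backslash G_\Sigma/\Gamma_0]$. After fixing $\sqrt p\in k$, the Satake isomorphism identifies it with $k[x^{\pm1}]^W$, where $x=(x_{v,j})_{v\in\Sigma,\,1\leq j\leq n}$. We call a maximal ideal $\n\subset\cH_\Sigma$ \emph{generic} if its Satake parameters are generic at each $v\in\Sigma$. We need two classical results.
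\begin{enumerate}
\item[(R1)] An unramified principal series representation $\Ind_P^{G_\Sigma}\chi$ with generic Satake parameters is irreducible. This is due to Vign\'eras, \cite[III.1]{Vig96}; see also \cite[\S7]{MS}.
\item[(R2)] Call a tuple of integers $\eta=(\eta_{v,j})$ \emph{regular} if $\eta_{v,1}>\cdots>\eta_{v,n}$ for all $v$. For such $\eta$, the Satake transform of $h_\eta=[\Gamma_0\diag(p^\eta)\Gamma_0]$ is a power of $\sqrt p$ times $\partial(x^\eta D)$, where
\[
D=\prod_v\prod_{i<j}(x_{v,i}-q_v^{-1}x_{v,j})\ ,\qquad \partial f=\frac{\sum_{w\in W}\mathrm{sgn}(w)\,w(f)}{\prod_v\prod_{i<j}(x_{v,i}-x_{v,j})}\ .
\]
This is Macdonald's formula, \cite[III.2, V.3]{Macdonald}.
\end{enumerate}

\begin{lemma}\label{regular coset}
If $\n$ is generic, then $h_\eta\notin\n$ for some regular $\eta$.
\end{lemma}

\begin{proof}
The operator $\partial$ is $k[x^{\pm1}]^W$-linear and sends $\prod x_{v,j}^{n-j}$ to $1$. So it induces a nonzero linear form on the finite-dimensional algebra $k[x^{\pm1}]/\n k[x^{\pm1}]$. By genericity, $D$ is a unit of this algebra. All its units have finite order, so every monomial equals some $x^\eta$ with $\eta$ regular. Thus the elements $x^\eta D$ with $\eta$ regular span the algebra, and $\partial$ is nonzero on one of them.
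\end{proof}

The groups $H^a(\Gamma_0,\Pi)$ are the derived functors of $\Pi\mapsto\Pi^{\Gamma_0}$ on the category of representations of $G_\Sigma$, so $\cH_\Sigma$ acts on them.

\begin{prop}\label{no generic parameter}
If $\Pi$ is admissible and degenerate, and $\n$ is generic, then $H^a(\Gamma_0,\Pi)_\n=0$ for all $a$.
\end{prop}

\begin{proof}
By Lemma~\ref{jacquet}, restriction to $T_0$ followed by projection to $\Pi_N$ factors as
\[
H^a(\Gamma_0,\Pi)\xrightarrow{\mathrm{res}}H^a(I,\Pi)=H^a(T_0/T_1,\Pi^{I_1})\cong H^a(T_0,\Pi_N)\ .
\]
The composite is $\cH_\Sigma$-linear, if $\cH_\Sigma$ acts on the target through the unnormalized Satake map $\cH_\Sigma\to k[T/T_0]$. For $a=0$ this is the definition of that map, and the general case follows because the source is a universal $\delta$-functor.

Take $\eta$ as in Lemma~\ref{regular coset}, and let $g=\diag(p^\eta)$. The operator $h_\eta$ factors through restriction to $\Gamma_0\cap g^{-1}\Gamma_0g$, which lies in $I$ as $\eta$ is regular. So $h_\eta$ kills the kernel of the composite, which is therefore injective after localization at $\n$.

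Suppose that $H^a(\Gamma_0,\Pi)_\n\neq0$. Then the finite-dimensional $T$-module $(\Pi_N)^{T_1}$ has a constituent $\chi$ with $H^a(T_0,\chi)_\n\neq0$. This forces $\chi$ to be trivial on $T_0$ and to lie above $\n$. As $T$ is commutative, $\chi$ is a quotient of $(\Pi_N)^{T_1}$, hence of $\Pi_N$. Frobenius reciprocity gives a nonzero map $\Pi\to\Ind_P^{G_\Sigma}\chi$, which is surjective by (R1). But $\Ind_P^{G_\Sigma}\chi$ is not degenerate. Indeed, both $\chi$ and $\psi_m$ are trivial on $P\cap\Gamma_m$, so $b\gamma\mapsto\chi(b)\psi_m(\gamma)$ defines a $\psi_m$-eigenvector supported on $P\Gamma_m$.
\end{proof}

\subsection{A relation between diamond operators}
For $t\in T_0/T_1$, put
\[
\Delta(t)=\prod_{1\neq w\in W}\big(t-w(t)\big)\in k[T_0/T_1]\ .
\]

\begin{prop}\label{diamond}
If $\Pi$ is degenerate, then $\Delta(t)$ kills $\Pi^{I_1}$.
\end{prop}

\begin{proof}
Regard $M=(\Pi_N)^{T_1}$ as a quotient of $\Pi_N$, and let $\Phi:\Pi\to\Ind_P^{G_\Sigma}M$ be the map given by Frobenius reciprocity. The finite group $T_0/T_1$ acts on the induced representation through its action on $M$, and this action commutes with the action $\varrho$ of $G_\Sigma$ by right translation. The sum $\Pi'$ of the translates of $\Phi(\Pi)$ under $T_0/T_1$ is degenerate.

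Let $v\in\Pi^{I_1}$, with image $\bar v\in M$, and consider the $I_1$-invariant vector
\[
f=\prod_{w\neq1}\big(\varrho(t)-w(t)\big)\,\Phi(v)\in\Pi'\ .
\]
Any $I_1$-invariant vector $f'$ satisfies $(\varrho(t)f')(w)=w(t)f'(w)$. Hence $f(w)=0$ for $w\neq1$, and $f(1)=\Delta(t)\bar v$. As $G_\Sigma=\bigsqcup_wPwI_1$, the function $f$ is supported on $PI_1=P\bar N_1$.

The translate $\varrho(z^{-2m})f$ is then supported on $P\bar N'$, where $\bar N'=z^{-2m}\bar N_1z^{2m}\subset\Gamma_{2m}$. Its restriction to $\Gamma_m$ is supported on $(P\cap\Gamma_m)\bar N'$. On this set it has the constant value $z^{-2m}f(1)$, and $\psi_m$ is trivial. So its projection to the $\psi_m$-eigenspace takes at $1$ the value $z^{-2m}f(1)$, up to a power of $p$. For large $m$ this projection is zero. Thus $\Delta(t)\bar v=0$, and $\Delta(t)v=0$ by Lemma~\ref{jacquet}.
\end{proof}

\section{Torsion classes and Galois representations}\label{sec final}

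We now return to Shimura varieties. We prove the vanishing statement, then the lifting statement, and finally combine them.

\subsection{Vanishing at hyperspecial level}
In the setting of Section~\ref{setup}, put
\[
\Pi^b=\varinjlim_\nu H^b(S_{K(\nu)},k)\ .
\]
This is a representation of $G_\Sigma$. Its invariants under an open pro-$p$ subgroup of $\Gamma_0$ are the cohomology at the corresponding level, so it is admissible. Theorem~\ref{whittaker} says that it is degenerate for $b\neq d$.

\begin{thm}\label{vanishing}
If $\n\subset\cH_\Sigma$ is generic, then $H^i(S_K,k)_\n=0$ for $i\neq d$.
\end{thm}

\begin{proof}
The direct limit of the singular cochain complexes of the $S_{K(\nu)}(\mathbb C)$ is a complex of representations of $G_\Sigma$. Its terms are $\Gamma_0$-acyclic, since $\Gamma_0/\Gamma_\nu$ acts freely on $S_{K(\nu)}(\mathbb C)$. This gives an $\cH_\Sigma$-linear spectral sequence
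\[
H^a(\Gamma_0,\Pi^b)\Rightarrow H^{a+b}(S_K,k)\ .
\]
By Proposition~\ref{no generic parameter}, only the row $b=d$ survives localization at $\n$. This proves the theorem for $i<d$. Poincar\'e duality inverts Satake parameters, which preserves genericity, so the case $i>d$ follows.
\end{proof}

\subsection{Lifting to characteristic zero}\label{sec lifting}
We begin with a lemma from linear algebra.

\begin{lemma}\label{amplitude}
Let $R=k[y_1,\ldots,y_r]/(y_1^\ell,\ldots,y_r^\ell)$. Let $\cC$ be a complex of finite free $R$-modules in degrees $[0,e]$ which is not acyclic. If each $y_i$ is null-homotopic on $\cC$, then $r\leq e$.
\end{lemma}

\begin{proof}
We may assume that $\cC$ is minimal. Its differential is then congruent to $\sum_jy_j\beta_j$ modulo $(y_1,\ldots,y_r)^2$, for endomorphisms $\beta_j$ of degree $1$ of $\cC\otimes_Rk$. Let $h_i$ be the endomorphism of $\cC\otimes_Rk$ induced by a null-homotopy of $y_i$. Comparing coefficients of $y_j$ gives
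\[
\beta_jh_i+h_i\beta_j=\delta_{ij}\ .
\]
Take a nonzero $v\in\cC\otimes_Rk$ of top degree, so that all $\beta_j$ kill $v$. The relations give $\beta_ih_ih_{i+1}\cdots h_rv=h_{i+1}\cdots h_rv$ for each $i$. Hence $h_1\cdots h_rv\neq0$, and its degree is at most $e-r$.
\end{proof}

Keep the PEL datum of Section~\ref{setup}. Let $S$ be a finite set of primes outside which $F$ and $G$ are unramified. Let $K=K_SK^S$, where $K_S$ is neat and $K^S$ is a product of hyperspecial subgroups $K_q$. Let $\T^S$ be the tensor product of the algebras $\Z[K_q\backslash G(\Q_q)/K_q]$ over the primes $q\notin S\cup\{\ell\}$ which split in $\cK$.

A system of Hecke eigenvalues is a homomorphism $\m:\T^S\to k$. We write $\m^Q$ for its restriction to $\T^{S\cup Q}$. Localizations are taken at the corresponding maximal ideal of the Hecke algebra over the coefficient ring. In particular, $H^i(S_K,\F_\ell)_\m$ is zero if and only if $H^i(S_K,k)_\m$ is.

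Fix a finite set of primes $S'\supset S\cup\{\ell\}$. By an \emph{auxiliary level} we mean a pair $(Q,K')$, where $Q$ is a finite set of primes outside $S'$ which split completely in $F$, and $K'$ is obtained from $K$ by shrinking the factors $K_p$ for $p\in Q$.

\begin{thm}\label{lifting}
Suppose that $H^\ast(S_K,k)_\m\neq0$. Then there are an auxiliary level $(Q,K')$ and a system of eigenvalues $\T^{S\cup Q}\to\bar\Z_\ell$ which occurs in $H^d(S_{K'},\bar\Q_\ell)$ and reduces to $\m^Q$.
\end{thm}

\begin{proof}
\emph{Step 1: A level below which $\m$ persists.} Let $i_0$ be the least degree such that $H^{i_0}(S_{K^\circ},k)_{\m^{Q^\circ}}\neq0$ for some auxiliary level $(Q^\circ,K^\circ)$, and fix such a level. Let $(Q,K')$ be an auxiliary level with $Q\supset Q^\circ$ and $K'\subset K^\circ$. We claim that $H^{i_0}(S_{K'},k)_{\m^Q}\neq0$. Choose an auxiliary level $(Q,K'')$ with $K''\subset K'$ normal in $K^\circ$. By the minimality of $i_0$ and the Hochschild-Serre spectral sequence, the nonzero group $H^{i_0}(S_{K^\circ},k)_{\m^Q}$ injects into the cohomology at level $K''$. This map factors through level $K'$, which proves the claim.

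\emph{Step 2: The auxiliary primes.} At a completely split prime, take $\Sigma$ to consist of all places above $u$. Then $T_0/T_1=(\F_p^\times)^g$ with $g=n[F^+:\Q]$, and $W$ is a group of permutations of $\{1,\ldots,g\}$ which does not depend on $p$. For $1\neq w\in W$, the integer
\[
e_w=\sum_jj^2-\sum_jj\,w(j)=\tfrac12\sum_j(j-w(j))^2
\]
is positive. Let $c$ be the order of vanishing of $\prod_{w\neq1}((1+x)^{e_w}-1)\in k[x]$ at $x=0$. Put $r=2d+1$, and choose $a\geq1$ with $\ell^{a-1}\geq cr$. Choose distinct primes $p_1,\ldots,p_r\notin S'\cup Q^\circ$ which split completely in $F(\mu_{\ell^a})$, and let $Q=Q^\circ\cup\{p_1,\ldots,p_r\}$. Let $K_0$ and $K_1$ be obtained from $K^\circ$ by replacing $\Gamma_0$ at each $p_i$ with $I$ and with $I_1$, respectively.

For each $i$, let $\Pi_i^b$ be the localization at $\m^Q$ of the representation $\Pi^b$ formed at the prime $p_i$, with level $K_1$ away from $p_i$. Thus $(\Pi_i^b)^{I_1}=H^b(S_{K_1},k)_{\m^Q}$.

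\emph{Step 3: Some $\Pi_i^b$ is not degenerate.} The abelian group $A=K_0/K_1=\prod_i(\F_{p_i}^\times)^g$ acts freely on $S_{K_1}(\mathbb C)$. Using a triangulation of the quotient, we see that
\[
\cC=R\Gamma(S_{K_1},k)_{\m^Q}
\]
is represented by a complex of finite projective $k[A]$-modules in degrees $[0,2d]$. Moreover, $\cC\otimes_{k[A]}k\cong R\Gamma(S_{K_0},k)_{\m^Q}$, which is nonzero by Step 1.

Suppose that all $\Pi_i^b$ are degenerate. Choose a generator $\zeta_i$ of $\F_{p_i}^\times$, and let $t_i=(\zeta_i,\zeta_i^2,\ldots,\zeta_i^g)$. By Proposition~\ref{diamond}, $\Delta(t_i)$ kills the cohomology of $\cC$. As this cohomology lies in $r$ consecutive degrees, $\Delta(t_i)^r$ acts as zero on $\cC$ in the derived category, and so is null-homotopic. Define a ring homomorphism
\[
k[A]\to R'=k[x_1,\ldots,x_r]/(x_1^{\ell^a},\ldots,x_r^{\ell^a})\ ,\qquad(\zeta_i^{n_1},\ldots,\zeta_i^{n_g})\mapsto(1+x_i)^{\sum_jjn_j}\ .
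\]
It is well defined because $\ell^a$ divides $p_i-1$, and it sends $\Delta(t_i)$ to a unit times $x_i^c$. Therefore $y_i=x_i^{\ell^{a-1}}$ is null-homotopic on $\cC\otimes_{k[A]}R'$. This complex is not acyclic, since its reduction to $k$ is not. As $R'$ is finite free over $k[y_1,\ldots,y_r]/(y_1^\ell,\ldots,y_r^\ell)$, Lemma~\ref{amplitude} gives $r\leq2d$, a contradiction.

\emph{Step 4: Lifting.} By Step 3, there are $i$ and $b$ such that $(\Pi_i^b)^{\psi_m}\neq0$ for infinitely many $m$. Choose one for which Theorem~\ref{whittaker} applies, and let $K'$ be obtained from $K_1$ by replacing $I_1$ with $\Gamma_{2m}$ at $p_i$. Then $R\Gamma(S_{K'},k)_{\m^Q}^{\psi_m}$ is nonzero and concentrated in degree $d$. Let $\Z_\ell^\ur$ be the strict henselization of $\Z_\ell$. The character $\psi_m$ has $p_i$-power order, so it lifts to $\Z_\ell^\ur$. Our complex is thus the reduction of a direct summand of the perfect complex $R\Gamma(S_{K'},\Z_\ell^\ur)_{\m^Q}$. This summand must be a nonzero free module placed in degree $d$. Any system of Hecke eigenvalues occurring in it over $\bar\Q_\ell$ has the required property.
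\end{proof}

\subsection{Conclusion}\label{conclusion}
We keep the notation of Section~\ref{sec lifting}, and assume from now on that we are in one of the two situations of \cite[\S6.3]{CS17}.

\textbf{Case 1.} The algebra $B$ is a division algebra, and the module $V$ is simple.

\textbf{Case 2.} We have $B=F$ and $F^+\neq\Q$, the group $G$ is quasi-split at every finite place, and every place of $F^+$ above $S$ splits in $F$.

Let $v$ be a place of $F$ above a prime $q\notin S\cup\{\ell\}$ which splits in $\cK$. Let $T_{j,v}\in\T^S$ be the double coset of the diagonal matrix in the factor $GL_n(F_v)$ of $G(\Q_q)$ which has $j$ entries equal to a uniformizer and $n-j$ entries equal to $1$. Put
\[
P_v(X)=\sum_{j=0}^n(-1)^jq_v^{j(j-1)/2}T_{j,v}X^{n-j}\ .
\]

The restriction to Cases 1 and 2 serves only to quote the following known result in characteristic $0$, which is also an input to \cite{CS17}.

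\begin{thm}\label{char zero}
Let $(Q,K')$ be an auxiliary level, and let $\phi:\T^{S\cup Q}\to\bar\Q_\ell$ be a system of eigenvalues occurring in $H^\ast(S_{K'},\bar\Q_\ell)$. Then there is a continuous representation $\Gal(\bar F/F)\to GL_n(\bar\Q_\ell)$, unramified outside $S\cup Q\cup\{\ell\}$, in which $\mathrm{Frob}_v$ has characteristic polynomial $\phi(P_v)$ for all $v$ as above which do not lie over $Q$.
\end{thm}

By Matsushima's formula, $\phi$ comes from a cohomological automorphic representation of $G$. The theorem combines base change to $GL_n$ (see \cite[Appendix A]{Labesse}, \cite[\S VI.2]{HT} and \cite{Badulescu} for Case 1, and \cite{ShinBC} for Case 2) with the description of the discrete spectrum in \cite{MW89} and the Galois representations of \cite{ShinGal} and \cite{CH}.

\begin{thm}\label{main theorem}
Let $\m:\T^S\to k$ be a system of Hecke eigenvalues, and suppose that $H^\ast(S_K,\F_\ell)_\m\neq0$.
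\begin{enumerate}
\item There is a unique continuous semisimple representation
\[
\rho_\m:\Gal(\bar F/F)\to GL_n(\bar\F_\ell)\ ,
\]
unramified outside $S\cup\{\ell\}$, such that $\rho_\m(\mathrm{Frob}_v)$ has characteristic polynomial $\m(P_v)$ for every $v$ above a prime $q\notin S\cup\{\ell\}$ which splits in $\cK$.
\item Suppose that there are a prime $p\notin S\cup\{\ell\}$, split as $uu^c$ in $\cK$, and an isomorphism $\iota:\bar\Q_p\cong\mathbb C$, such that $\rho_\m$ is generic at every active place $v|u$. Then $H^i(S_K,\F_\ell)_\m=0$ for $i\neq d$.
\end{enumerate}
\end{thm}

\begin{remark}
This contains Theorem~\ref{main intro}. Indeed, a prime $p$ as in that theorem is unramified in the Galois closure over $\Q$ of $\bar F^{\ker\rho_\m}(\mu_\ell)$. By Chebotarev's theorem, we may replace it by a prime outside $S\cup\{\ell\}$ with the same Frobenius class, and then (2) applies.
\end{remark}

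\begin{remark}
If $G$ is indefinite at only one real place of $F^+$, it suffices that $\rho_\m$ be unramified and generic at one place $v\nmid\ell$. By Chebotarev's theorem, we may take $v$ of degree one over a prime outside $S\cup\{\ell\}$. One then chooses $u$ and $\iota$ so that $v$ is the only active place.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{main theorem}]
For (1), apply Theorem~\ref{lifting} with $S'=S\cup\{\ell\}$, and then Theorem~\ref{char zero}. Reducing modulo $\ell$ and semisimplifying, we get a representation $\rho_1$ which has the required properties away from a finite set $Q_1$. Repeat this with $S'=S\cup\{\ell\}\cup Q_1$, to get $\rho_2$ and a set $Q_2$ disjoint from $Q_1$. The places of $F$ above primes which split in $\cK$ have density one. So $\rho_1\cong\rho_2$ by the theorems of Chebotarev and Brauer-Nesbitt, and this representation has the required properties at all places. The same argument gives uniqueness.

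For (2), let $\Sigma$ be the set of active places, and let $\n\subset\cH_\Sigma$ be the maximal ideal determined by $\m$. By (1), the Satake parameters of $\n$ at $v\in\Sigma$ are the eigenvalues of $\rho_\m(\mathrm{Frob}_v)$ multiplied by $q_v^{(1-n)/2}$. Hence $\n$ is generic. As $H^i(S_K,k)_\m$ is a direct summand of $H^i(S_K,k)_\n$, the result follows from Theorem~\ref{vanishing}.
\end{proof}

\begin{thebibliography}{DvHKZ24}

\bibitem[ABIM10]{ABIM} L.~Avramov, R.-O.~Buchweitz, S.~Iyengar and C.~Miller, \emph{Homology of perfect complexes}, Adv. Math. \textbf{223} (2010).

\bibitem[AHTW26]{AHTW} L.~A'Campo, B.~Hevesi, J.~Thorne and D.~Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.

\bibitem[Bad08]{Badulescu} A.~I.~Badulescu, \emph{Global Jacquet-Langlands correspondence, multiplicity one and classification of automorphic representations}, Invent. Math. \textbf{172} (2008).

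\bibitem[Ber93]{Ber93} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993).

\bibitem[Ber96]{Ber96} V.~Berkovich, \emph{Vanishing cycles for formal schemes. II}, Invent. Math. \textbf{125} (1996).

\bibitem[Boy19]{Boyer} P.~Boyer, \emph{Sur la torsion dans la cohomologie des vari\'et\'es de Shimura de Kottwitz-Harris-Taylor}, J. Inst. Math. Jussieu \textbf{18} (2019).

\bibitem[Car83]{Carlsson} G.~Carlsson, \emph{On the homology of finite free $(\Z/2)^n$-complexes}, Invent. Math. \textbf{74} (1983).

\bibitem[CG18]{CG} F.~Calegari and D.~Geraghty, \emph{Modularity lifting beyond the Taylor-Wiles method}, Invent. Math. \textbf{211} (2018).

\bibitem[CH13]{CH} G.~Chenevier and M.~Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. \textbf{1} (2013).

\bibitem[CS17]{CS17} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017); arXiv:1511.02418.

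\bibitem[DvHKZ24]{DvHKZ} P.~Daniels, P.~van Hoften, D.~Kim and M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.

\bibitem[Far08]{Fargues} L.~Fargues, \emph{L'isomorphisme entre les tours de Lubin-Tate et de Drinfeld et applications cohomologiques}, in Progr. Math. \textbf{262}, Birkh\"auser, 2008.

\bibitem[FS21]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GN17]{GN} W.~Goldring and M.-H.~Nicole, \emph{The $\mu$-ordinary Hasse invariant of unitary Shimura varieties}, J. Reine Angew. Math. \textbf{728} (2017).

\bibitem[Han20]{Hansen} D.~Hansen, \emph{Vanishing and comparison theorems in rigid analytic geometry}, Compos. Math. \textbf{156} (2020).

\bibitem[HL23]{HL} L.~Hamann and S.~Y.~Lee, \emph{Torsion vanishing for some Shimura varieties}, arXiv:2309.08705.

\bibitem[How25]{Howe} S.~Howe, \emph{The geometric Sen morphism is the unique lift of the Kodaira-Spencer morphism}, arXiv:2512.09669.

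\bibitem[HT01]{HT} M.~Harris and R.~Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies \textbf{151}, Princeton, 2001.

\bibitem[Kat81]{Katz} N.~Katz, \emph{Serre-Tate local moduli}, in Lecture Notes in Math. \textbf{868}, Springer, 1981.

\bibitem[Kos21]{Kos} T.~Koshikawa, \emph{On the generic part of the cohomology of local and global Shimura varieties}, arXiv:2106.10602.

\bibitem[Kot92]{Kottwitz} R.~Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem[Lab99]{Labesse} J.-P.~Labesse, \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque \textbf{257} (1999), Appendix A by L.~Clozel and J.-P.~Labesse.

\bibitem[Lan11]{Lan} K.-W.~Lan, \emph{Elevators for degenerations of PEL structures}, Math. Res. Lett. \textbf{18} (2011).

\bibitem[Mac95]{Macdonald} I.~G.~Macdonald, \emph{Symmetric functions and Hall polynomials}, second edition, Oxford, 1995.

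\bibitem[Mes72]{Messing} W.~Messing, \emph{The crystals associated to Barsotti-Tate groups: with applications to abelian schemes}, Lecture Notes in Math. \textbf{264}, Springer, 1972.

\bibitem[MS14]{MS} A.~M\'{\i}nguez and V.~S\'echerre, \emph{Repr\'esentations lisses modulo $\ell$ de $GL_m(D)$}, Duke Math. J. \textbf{163} (2014).

\bibitem[MW87]{MW87} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. \textbf{196} (1987).

\bibitem[MW89]{MW89} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989).

\bibitem[Pan22]{Pan} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi \textbf{10} (2022).

\bibitem[Ram98]{Ramero} L.~Ramero, \emph{On a class of \'etale analytic sheaves}, J. Algebraic Geom. \textbf{7} (1998).

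\bibitem[RC22]{RC} J.~E.~Rodr\'{\i}guez Camargo, \emph{Geometric Sen theory over rigid analytic spaces}, arXiv:2205.02016.

\bibitem[Rod75]{Rodier} F.~Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, in Lecture Notes in Math. \textbf{466}, Springer, 1975.

\bibitem[Sch15]{Scholze} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. \textbf{182} (2015).

\bibitem[Shi11]{ShinGal} S.~W.~Shin, \emph{Galois representations arising from some compact Shimura varieties}, Ann. of Math. \textbf{173} (2011).

\bibitem[Shi14]{ShinBC} S.~W.~Shin, \emph{On the cohomological base change for unitary similitude groups}, appendix to W.~Goldring, \emph{Galois representations associated to holomorphic limits of discrete series}, Compos. Math. \textbf{150} (2014).

\bibitem[SW13]{SW} P.~Scholze and J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. \textbf{1} (2013).

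\bibitem[Tay08]{Taylor} R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations. II}, Publ. Math. IH\'ES \textbf{108} (2008).

\bibitem[Vig96]{Vig96} M.-F.~Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\neq p$}, Progr. Math. \textbf{137}, Birkh\"auser, 1996.

\bibitem[Vig16]{Vig16} M.-F.~Vign\'eras, \emph{The pro-$p$-Iwahori Hecke algebra of a reductive $p$-adic group I}, Compos. Math. \textbf{152} (2016).

\bibitem[YZ25]{YZ} X.~Yang and X.~Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, arXiv:2505.04329.

\end{thebibliography}

\end{document}
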